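# The ring of conditions of an arbitrary spherical homogeneous space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rational ring of conditions of every spherical homogeneous space $G/H$. It is a ring of families of piecewise polynomial functions, indexed by the Borel orbits in $G/H$, modulo the Weyl-invariant polynomials of positive degree. The description mentions no compactification, and the proof uses no classification. We deduce a formula for intersection numbers in all codimensions, and Newton polytope formulas for the Euler characteristic and the $\chi_y$-genus of generic complete intersections. The main step is to find one torus orbit in each Borel orbit such that, in every regular compactification, the closures of these torus orbits partition the torus-fixed points.

## 1. Introduction

### 1.1. Previous results

Let $G$ be a connected complex reductive group and $\Omega=G/H$ a spherical homogeneous space of dimension $n$. The *ring of conditions* $C^*(\Omega)$ consists of cycles on $\Omega$. Two cycles are identified if they have the same intersection numbers with general translates of all subvarieties of complementary dimension. De Concini and Procesi [DP] introduced this ring as a foundation for Schubert's enumerative calculus and proved that
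$$C^*(\Omega)=\varinjlim_X H^{2*}(X).$$
Here $X$ runs over the *regular* compactifications of $\Omega$, meaning the smooth projective toroidal ones; see also [KK20, §§3–4]. We use rational coefficients throughout.

Explicit descriptions were known for:

- tori [FS, Br96];
- adjoint semisimple groups [St];
- spaces of rank one [Gi];
- horospherical spaces, by Hofscheier [Ho] and Hofscheier, Khovanskii and Monin [HKM].

Brion and Joshua [BJ] treated compactifications of spaces of minimal rank.

For general $\Omega$, the results of [BDP] and [Br97, §7] express the equivariant cohomology of a given $X$ through the isotropy groups of all its orbits, or through its fixed loci under subtori. They take these data on $X$ as input. Intersection numbers of hypersurfaces are given by the Brion–Kazarnovskii formula [Br89]. Kaveh and Khovanskii used it to describe a ring built from hypersurfaces only. They wrote [KK20, §1]:

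> it is unlikely that for an arbitrary spherical homogeneous space, one can find such nice and transparent descriptions for the ring of conditions in terms of combinatorial data.

A related problem is to compute the Euler characteristic of a generic complete intersection from Newton polytopes. Khovanskii [Kh] solved it for tori and Kiritchenko [Ki] for reductive groups. The Chern classes needed in minimal rank are in [BJ]. For general $\Omega$, the arithmetic genus and many of the numbers $h^{p,0}$ were found in [KK16].

We solve both problems for every $\Omega$.

### 1.2. The ring

Fix a Borel subgroup $B=TU$, and let $W$ be the Weyl group. Put $N=X_*(T)\otimes\mathbb Q$, with closed dominant chamber $N^+$. Let $S$ be the ring of polynomial functions on $N$.

Let $\mathcal B$ be the finite set of $B$-orbits in $\Omega$. For $Y\in\mathcal B$, let $M_Y\subset X^*(T)$ be the lattice of weights of $B$-eigenfunctions on $Y$. Its rank is the *rank* of $Y$.

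For a simple root $\alpha$, let $P_\alpha\supset B$ be the minimal parabolic subgroup. The set $P_\alpha Y$ contains at most one $B$-orbit other than $Y$ with the same rank as $Y$. Define $s_\alpha\cdot Y$ to be that orbit if it exists, and $Y$ otherwise. Knop [Kn95] proved that this defines an action of $W$ on $\mathcal B$, and that $M_{w\cdot Y}=wM_Y$.

The *orbit datum* of $\Omega$ consists of the set $\mathcal B$, the lattices $M_Y$, and the partitions of $\mathcal B$ into $P_\alpha$-orbits, with the open member of each part marked.

Let $\mathrm{PP}_Y$ be the ring of functions $N\to\mathbb Q$ that are polynomial on each closed chamber of some finite arrangement of hyperplanes $\ker\mu$ with $\mu\in M_Y$. Let $\mathcal A$ be the graded $S^W$-algebra of families $f=(f_Y)\in\prod_{Y\in\mathcal B}\mathrm{PP}_Y$ such that:

- **(A1)** $f_{w\cdot Y}(w\lambda)=f_Y(\lambda)$ for all $w\in W$ and $\lambda\in N$;
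- **(A2)** $f_Y=f_{Y'}$ on $N^+\cap\ker\alpha$ whenever $\alpha$ is simple and $P_\alpha Y=P_\alpha Y'$.

**Theorem A.** *For every spherical homogeneous space there are canonical isomorphisms of graded rings*
$$\varinjlim_X H_G^{2*}(X)\cong\mathcal A,\qquad C^*(\Omega)\cong \mathcal A/S^W_+\mathcal A .$$

Here $S^W_+$ is spanned by the invariants of positive degree. The proof rests on the following structure theorem. We write $\dot w$ for a representative of $w\in W$ in $G$.

**Theorem B.** *Each $Y\in\mathcal B$ contains a point $y_Y$ with $B\dot w\,y_Y=w\cdot Y$ for all $w\in W$, such that the following hold for every regular compactification $X$.*

1. *The toric varieties $F_Y=\overline{Ty_Y}\subset X$ are pairwise disjoint, and together they contain all $T$-fixed points of $X$.*
2. *The fan of $F_Y$ in $N$ is* unimodular*: each maximal cone has the form $\{m_1\ge0,\dots,m_k\ge0\}$ for a basis $m_1,\dots,m_k$ of $M_Y$.*
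3. *The ring $H_G^{2*}(X)$ is the subring $\mathcal A_X\subset\mathcal A$ of families such that each $f_Y$ is polynomial on the cones of the fan of $F_Y$.*

### 1.3. Intersection numbers and complete intersections

For general $\lambda\in N$, the limit $\lim_{t\to0}\operatorname{Ad}\lambda(t)\,\mathfrak g_{y_Y}$ of the isotropy algebra is a $T$-stable subspace of $\mathfrak g$. Let $\Psi(Y,\lambda)$ be the set of roots that do not occur in it.

A *linear system* is a nonzero finite-dimensional $G$-submodule $E\subset H^0(\Omega,L)$, where $L$ is a $G$-linearized line bundle. Its *Newton polytope* $\Delta_Y(E)$ is the convex hull of the $T$-weights of the restriction of $E$ to the torus orbit $Ty_Y$. Section 7 gives combinatorial rules for $\Psi$ and $\Delta_Y(E)$.

Let $f\in\mathcal A$ and linear systems $E_1,\dots,E_q$ be given. For each $Y$ choose a complete fan in $N$ that is unimodular for $M_Y$. Choose it so fine that on each maximal cone $C$:

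- $f_Y$ is a polynomial $f_C$;
- $\Psi(Y,\cdot)$ has a constant value $\Psi_C$;
- the support function $\lambda\mapsto\max_{\mu\in\Delta_Y(E_j)}\mu(\lambda)$ is a linear form $v_{j,C}$.

Let $I_C$ be the basis of $M_Y$ defining $C$. The sums below run over all $Y$ and all maximal cones $C$ of its fan.

**Theorem C.** *If $f$ is homogeneous of degree $n$, the degree of the corresponding zero-cycle is*
$$\deg f=\sum_{Y,C}\frac{f_C}{\prod_{m\in I_C}m\ \prod_{\beta\in\Psi_C}\beta}.\tag{1}$$
*The class of a general hypersurface in $E_j$ is the family of support functions of the polytopes $\Delta_Y(E_j)$.*

*Let $V\subset\Omega$ be the common zero set of general sections of $E_1,\dots,E_q$. Then $\chi(V)$ is the value at the origin of*
$$\sum_{Y,C}\ \prod_{m\in I_C}\frac1m\ \prod_{\beta\in\Psi_C}\frac{1+\beta}{\beta}\ \prod_{j=1}^q\frac{v_{j,C}}{1+v_{j,C}}.\tag{2}$$
*The genus $\sum_{p,i}(-1)^{i-p}\dim\operatorname{Gr}_F^pH^i(V)\,u^p$ is the value at the origin of*
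$$\sum_{Y,C}\ \prod_{m\in I_C}\frac{1+u}{1-e^{-m}}\ \prod_{\beta\in\Psi_C}\frac{1+ue^{-\beta}}{1-e^{-\beta}}\ \prod_{j=1}^q\frac{1-e^{-v_{j,C}}}{1+ue^{-v_{j,C}}},\tag{3}$$
*expanded in powers of $u$. Both sums are regular at the origin.*

Our combinatorial input is the orbit datum. It is known explicitly for many classes of spaces, including all symmetric spaces [RS] and all spaces with $H\subset B$ [GP]. We do not give a rule converting Luna's homogeneous spherical datum into it.

For the open $B$-orbit, the tori $Ty_Y$ are Knop's generic flats [Kn94]. For symmetric spaces they come from the maximal tori stable under the involution. Our construction extends both. Ressayre [Re] earlier classified the orbits of Knop's action by subtori of $H$.

## 2. Flat points

We recall the rank one analysis of [Kn95, §§3–4]. Let $y\in\Omega$, let $\alpha$ be simple, and let $\bar H$ be the image of the stabilizer $(P_\alpha)_y$ in $\operatorname{Aut}(P_\alpha/B)=PGL_2$. The $B$-orbits in $P_\alpha y$ correspond to the $\bar H$-orbits in $\mathbb P^1$. The orbits $By$ and $B\dot s_\alpha y$ correspond to the orbits of the two $T$-fixed points $0,\infty$. There are four cases.

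- **(G)** $\bar H=PGL_2$. There is one orbit.
- **(U)** $\bar H$ fixes a point $p$ and contains the unipotent group fixing $p$. There are two orbits, of equal rank.
- **(T)** $\bar H$ is a maximal torus. The two closed orbits have rank one less than the open orbit.
- **(N)** $\bar H$ is the normalizer of a maximal torus. The closed orbit has rank one less than the open orbit.

Regard elements of $X^*(T)\otimes\mathbb C$ as linear forms on $\mathfrak g$ vanishing on all root spaces.

**Definition.** A point $y\in\Omega$ is *flat* if $\mathfrak g_y$ is annihilated by some $\xi\in X^*(T/T_y)\otimes\mathbb C$ that lies in no proper rational subspace of this space.

If $y$ is flat, then so is $\dot wy$.

**Proposition 1.** *Every $B$-orbit contains a flat point. If $y\in Y$ is flat, then $B\dot wy=w\cdot Y$ for all $w\in W$.*

*Proof. Existence.* Choose $y\in Y$ such that a maximal torus $A$ of $B_y$ lies in $T$. Choose $\xi\in X^*(T/A)\otimes\mathbb C$ in no proper rational subspace. It vanishes on $\mathfrak b\cap\mathfrak g_y=\operatorname{Lie}A\oplus\mathfrak u_y$. So there is an $A$-invariant form $\eta\in\mathfrak g^*$ that equals $\xi$ on $\mathfrak b$ and vanishes on $\mathfrak g_y$. Identifying $\mathfrak g^*$ with $\mathfrak g$ by an invariant form, we have $\eta\in\xi+\mathfrak u^A$.

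A root $\beta$ of $\mathfrak u^A$ lies in $X^*(T/A)$, so $\beta^\vee$ does not vanish on this lattice. Hence $\xi(\beta^\vee)\neq0$. The orbit $U^A\xi$ is therefore open in $\xi+\mathfrak u^A$. It is also closed, because $U^A$ is unipotent. So $\eta=g\xi$ for some $g\in U^A$. Now $\xi$ annihilates $\mathfrak g_{g^{-1}y}$, and $A$ is the identity component of $T_{g^{-1}y}$. Thus $g^{-1}y$ is flat.

*Ranks.* Let $y\in Y$ be flat, with form $\xi$. Since $\xi$ vanishes on $\mathfrak b_y$, it lies in $M_Y\otimes\mathbb C$. As $M_Y\subset X^*(T/T_y)$, the genericity of $\xi$ gives $\operatorname{rk}Y=\dim Ty$. The same applies to $\dot s_\alpha y$. So $Y$ and $B\dot s_\alpha y$ have the same rank.

*The action.* If $B\dot s_\alpha y\ne Y$, it follows that $B\dot s_\alpha y=s_\alpha\cdot Y$.

Suppose that $B\dot s_\alpha y=Y$ but $s_\alpha\cdot Y\neq Y$. Then we are in case (U), with $p\ne0,\infty$. By Jordan decomposition, a nonzero nilpotent element of $\operatorname{Lie}\bar H$ lifts to a nilpotent $e\in\operatorname{Lie}(P_\alpha)_y$. This element lies in the sum of $\mathbb C\alpha^\vee$ and the root spaces. Its $\alpha^\vee$-coefficient is nonzero because $p\neq0,\infty$.

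So $\xi(e)=0$ gives $\xi(\alpha^\vee)=0$. By the genericity of $\xi$, the coroot $\alpha^\vee$ takes values in $T_y$. Then $\bar H$ contains the torus fixing $0$ and $\infty$. That torus moves $p$, a contradiction.

Thus $B\dot s_\alpha y=s_\alpha\cdot By$ for every flat $y$. Induction on the length of $w$ finishes the proof. ∎

We fix a flat point $y_Y$ in each $Y\in\mathcal B$.

## 3. Attracting sets

We use the following standard facts [Ti, §29], [BiBr].

- Every equivariant completion of $\Omega$ is dominated by a regular compactification $X$.
- The boundary $D=X\setminus\Omega$ is a simple normal crossing divisor with $G$-stable components $D_i$.
- The action map $\mathfrak g\otimes\mathcal O_X\to\mathcal T:=T_X(-\log D)$ is surjective. In particular, the $G$-orbits are the connected components of the strata of $(X,D)$.

Let $x\in X^T$. Its tangent weights are of two kinds. The weights of $T_x(Gx)$ form a set $\Psi_x$ of roots, each of multiplicity one. The others are the *normal weights* $m_1,\dots,m_k$, one for each $D_i$ through $x$.

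The normal weights are linearly independent. Indeed, the residue map $\mathcal T_x\to\mathbb C^k$, given by $dz_i/z_i$ for $T$-semi-invariant local equations $z_i$ of the $D_i$, is $T$-invariant and surjective. So $\operatorname{Lie}T\to\mathbb C^k$ is surjective, and this map is $(m_1,\dots,m_k)$.

In particular $X^T$ is finite, and the cone
$$C_x=\{\lambda\in N: m_1(\lambda)\ge0,\dots,m_k(\lambda)\ge0\}$$
has nonempty interior. Call $\lambda$ *generic* if no root and no normal weight at any fixed point vanishes on it.

For $\lambda\in N$, limits and fixed points refer to an integral positive multiple of $\lambda$. Let $P(\lambda)$ be the parabolic subgroup whose roots satisfy $\beta(\lambda)\ge0$. Let $G^\lambda$ be its Levi subgroup containing $T$, with Weyl group $W_\lambda$.

Write $Z(x,\lambda)$ for the component of $X^\lambda$ through $x$. For such a component $Z$, put
$$Z^+=\{p\in X:\lim_{t\to0}\lambda(t)p\in Z\}.$$
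By [BB], the set $Z^+$ is smooth, irreducible and locally closed. It is stable under $P(\lambda)$. For generic $\lambda$ it is an affine space, the *$\lambda$-cell* of $x$.

Near $x$, choose local coordinates that are $T$-eigenfunctions and include the $z_i$. Then $Z$ and $Z^+$ are locally the coordinate subspaces for the tangent weights with $\mu(\lambda)=0$ and $\mu(\lambda)\geq0$, respectively. This gives:

**(∗)** If $\lambda'$ is generic and sufficiently close to $\lambda$, the $\lambda'$-cell of $x$ lies in $Z(x,\lambda)^+$. Its codimension there is the number of tangent weights $\mu$ at $x$ with $\mu(\lambda)=0>\mu(\lambda')$.

The transitivity statement in the next lemma is due to Brion and Luna [BL].

**Lemma 2.** *Let $x\in X^T$, $\lambda\in N$ and $Z=Z(x,\lambda)$.*

*(a) The set $Z^+$ meets $\Omega$ if and only if $\lambda\in C_x$. In that case $Z^+\cap\Omega$ is a single $P(\lambda)$-orbit.*

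*(b) If $x'\in Z^T$ and no normal weight at $x$ or $x'$ vanishes on $\lambda$, then $x'\in W_\lambda x$.*

*(c) If $\lambda\in C_x$ is generic and dominant, and $Y=Z^+\cap\Omega$, then the normal weights at $x$ form a basis of $M_Y$.*

*Proof.* (a) The first assertion follows from the local coordinates. Let $\lambda\in C_x$. Consider the subbundle of $\mathcal T|_Z$ on which $\lambda$ has nonnegative weights. It is the image of $\operatorname{Lie}P(\lambda)$. Computed at $x$, its rank is
$$k+\#\{\beta\in\Psi_x:\beta(\lambda)\ge0\}=\dim Z^+.$$
The locus where $\operatorname{Lie}P(\lambda)\to\mathcal T$ has rank at least $\dim Z^+$ is open, is $\lambda$-stable, and contains $Z$. So it contains $Z^+$. Hence every $P(\lambda)$-orbit in the irreducible variety $Z^+\cap\Omega$ is open.

(b) A boundary component through a point of $Z^T$ contains $Z$ exactly when its normal weight is nonzero on $\lambda$. Let $Z^\circ$ be the complement in $Z$ of the boundary components that do not contain $Z$. Then $x,x'\in Z^\circ$.

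The set $Z^\circ$ is irreducible and lies in one stratum, so it lies in $Gx$. At each $p\in Z^\circ$ its tangent space lies in $(\mathfrak g/\mathfrak g_p)^\lambda$, which is the image of $\operatorname{Lie}G^\lambda$. So $Z^\circ$ is one $G^\lambda$-orbit. By the conjugacy of maximal tori in a stabilizer, its $T$-fixed points form one $W_\lambda$-orbit.

(c) The affine space $Z^+$ misses the $D_j$ that do not contain $x$. It meets each $D_i\ni x$ in the cell of $x$ in $D_i$, which is an irreducible $B$-stable hypersurface. An equation of this hypersurface is a $B$-eigenfunction of weight $-m_i$. Every $B$-eigenfunction on $Y$ is invertible, so it is a constant times a Laurent monomial in these equations. ∎

## 4. Proof of Theorem B, parts 1 and 2

Let $y\in Y$ be flat and $F=\overline{Ty}\subset X$. Like any projective torus orbit closure, $F$ has a complete fan in $N$. Its maximal cones $K_x$ are indexed by $x\in F^T$. The interior of $K_x$ consists of the $\lambda$ with $\lim_{t\to0}\lambda(t)y=x$.

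For any $\lambda\in K_x$, this limit lies in a $T$-orbit whose closure contains $x$. Hence
$$y\in Z(x,\lambda)^+\qquad\text{for all }\lambda\in K_x.\tag{4}$$
By Lemma 2(a), $K_x\subset C_x$.

**Step 1. The normal weights at each $x\in F^T$ form a basis of $M_Y$.**

Choose a generic $\lambda\in K_x$, and $w$ with $w\lambda$ dominant. The $w\lambda$-cell of $wx$ contains $\dot wy$. By Proposition 1, it meets $\Omega$ in $w\cdot Y$. By Lemma 2(c), the normal weights at $wx$ form a basis of $M_{w\cdot Y}=wM_Y$.

**Step 2. $K_x=C_x$ for each $x\in F^T$.**

Suppose not. Then some facet of $K_x$ meets the interior of $C_x$. Let $\lambda_0$ be a general point of this facet inside the interior of $C_x$. Let $K_{x'}$ be the maximal cone on the other side. By (4), $x$ and $x'$ lie in the same component $Z$ of $X^{\lambda_0}$.

All boundary components through $x$ contain $Z$, since their normal weights are positive on $\lambda_0$. By Step 1, no further boundary component passes through $x'$. Lemma 2(b) gives $x'\in W_{\lambda_0}x$. As $\lambda_0$ is general in a hyperplane and $x'\neq x$, that hyperplane is $\ker\alpha$ for a root $\alpha$, and $x'=s_\alpha x$.

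Replace $y$ by a suitable $\dot wy$. We may then assume that $\lambda_0$ is dominant, $\alpha$ is simple, and $\alpha\geq0$ on $K_x$. Now $Z^+\cap\Omega=P_\alpha Y$. Choose a generic dominant $\lambda$ close to $\lambda_0$.

We have $\lambda\in K_x$ and $s_\alpha\lambda\in K_{x'}$. So both $y$ and $\dot s_\alpha y$ lie in the $\lambda$-cell of $x$. Lemma 2(a) and Proposition 1 give $s_\alpha\cdot Y=Y$.

On the other hand, $\lambda_0$ is interior to $C_{x'}=s_\alpha C_x$. So the $\lambda$-cell of $x'$ meets $\Omega$ in a $B$-orbit $Y'\ne Y$. By (∗), $Y'\subset P_\alpha Y$. By Lemma 2(c), $Y'$ has the same rank as $Y$. Hence $s_\alpha\cdot Y=Y'$, a contradiction.

Steps 1 and 2 prove part 2.

**Step 3. Each $x\in X^T$ lies on exactly one $F_Y$.**

Choose a generic $\lambda\in C_x$, and $w$ with $w\lambda$ dominant. By Proposition 1, the points $\dot wy_Y$ represent each $B$-orbit exactly once. So the points $y_Y$ represent each $P(\lambda)$-orbit exactly once. By Lemma 2(a), exactly one $y_Y$ lies in the $\lambda$-cell of $x$. By Step 2, $y_Y$ lies in this cell if and only if $x\in F_Y$.

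A nonempty intersection $F_Y\cap F_{Y'}$ contains a $T$-fixed point. This proves part 1. ∎

## 5. Proof of Theorem B, part 3, and of Theorem A

We use these standard facts for smooth projective $X$; see [Br98].

- $H_G^*(X)=H_T^*(X)^W$ and $H^*(X)=H_G^*(X)/S^W_+H_G^*(X)$.
- Restriction $a\mapsto(a_x)_{x\in X^T}$ embeds $H_T^*(X)$ in $\prod_{x\in X^T}S$.
- The image is the intersection of the images of $H_T^*(X^{T'})$ over all subtori $T'$ of codimension one. This is the Chang–Skjelbred theorem [CS].

Call a tuple $(a_x)\in\prod_{x\in X^T}S$ *compatible* if:

- **(i)** $a_{wx}(w\lambda)=a_x(\lambda)$ for all $w,x,\lambda$;
- **(ii)** $a_x(\lambda)=a_{x'}(\lambda)$ whenever $\lambda\in C_x$ and $x'\in Z(x,\lambda)^T$.

**Lemma 3.** *The compatible tuples are exactly the restrictions of classes in $H_G^*(X)$.*

*Proof.* The restriction of a class satisfies (i) by $W$-invariance. It satisfies (ii) because $\lambda$ acts trivially on the connected variety $Z(x,\lambda)$.

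Conversely, let $(a_x)$ be compatible. Let $T'$ be the connected kernel of a character $\mu\ne0$, and let $Z$ be a component of $X^{T'}$. It suffices to show that $(a_x)_{x\in Z^T}$ comes from $H_T^*(Z)$.

*The polynomials $a_x$, for $x\in Z^T$, are congruent modulo $\mu$.* Suppose first that some $x\in Z^T$ has a normal weight proportional to $\mu$. Then $C_x\cap\ker\mu$ is a facet of $C_x$. By (ii), all the polynomials agree on this facet, hence on $\ker\mu$.

Otherwise, apply Lemma 2(b) to a general $\lambda\in\ker\mu$. It shows that $Z^T$ lies in one orbit of a subgroup of $W$ fixing $\ker\mu$ pointwise. Then (i) gives the congruences.

*We have $\dim Z\le2$* (compare [Br97, §7.1]). Consider the fixed point $x$ of $Z$ at which all tangent weights of $Z$ are positive multiples of $\mu$. At most one of them belongs to $\Psi_x$, and at most one is a normal weight. If $\dim Z=2$, both kinds occur, and we may take $\mu$ to be a root $\alpha$.

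If $Z$ is a point or $\mathbb P^1$, the congruences suffice.

Let $Z$ be a surface with $r$ fixed points. Write the product of its tangent weights at $x$ as $\epsilon_x\alpha^2$, with $\epsilon_x\in\mathbb Q^\times$. The even Betti numbers of $Z$ are $1,r-2,1$. So the image of $H^{2j}_{T/T'}(Z)$ in $\alpha^j\mathbb Q^r$ has dimension $1$ for $j=0$, dimension $r-1$ for $j=1$, and dimension $r$ for $j\geq2$. By the localization formula, $\sum_x1/\epsilon_x=0$, and the image for $j=1$ is the hyperplane $\sum_x c_x/\epsilon_x=0$.

It follows that a tuple of congruent polynomials comes from $H_T^*(Z)=S\otimes_{\mathbb Q[\alpha]}H^*_{T/T'}(Z)$ exactly when
$$R=\sum_{x\in Z^T}\frac{a_x}{\epsilon_x\alpha^2}$$
is a polynomial. The congruences and $\sum_x1/\epsilon_x=0$ give $\alpha R\in S$.

The centralizer of $T'$ is connected and contains $\dot s_\alpha$, so $\dot s_\alpha$ preserves $Z$. By (i), $R$ is $s_\alpha$-invariant. Thus the polynomial $\alpha R$ is anti-invariant, and so it is divisible by $\alpha$. Hence $R\in S$. ∎

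**Lemma 4.** *Setting $f_Y=a_x$ on $C_x$, for $x\in F_Y^T$, identifies the ring of compatible tuples with $\mathcal A_X$.*

*Proof.* Consider functions $\phi:\Omega\times N\to\mathbb Q$ such that
$$\phi(gy,\lambda)=\phi(y,\lambda)\ \text{ for } g\in P(\lambda),\qquad \phi(\dot wy,w\lambda)=\phi(y,\lambda)\ \text{ for } w\in W.\tag{5}$$
Giving such a function is the same as giving its restriction to $\Omega\times N^+$, subject to the first condition.

For dominant $\lambda$, the group $P(\lambda)$ is generated by $B$ and the $P_\alpha$ with $\alpha(\lambda)=0$. Also, by Proposition 1,
$$\phi(y_Y,\lambda)=\phi(y_{w\cdot Y},w\lambda)\quad\text{whenever } w\lambda\in N^+.$$
Therefore $f_Y(\lambda)=\phi(y_Y,\lambda)$ defines a bijection between the functions satisfying (5) and the families of arbitrary functions on $N$ satisfying (A1) and (A2).

Given a compatible tuple, set
$$\phi(y,\lambda)=a_x(\lambda)\quad\text{for any } x\in X^T \text{ with } y\in Z(x,\lambda)^+.\tag{6}$$
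This is well defined by Lemma 2(a) and (ii). It satisfies (5) by (i) and the $P(\lambda)$-stability of attracting sets. By (4) and Step 2 of §4, the associated family has $f_Y=a_x$ on $C_x$ for $x\in F_Y^T$. So it lies in $\mathcal A_X$.

Conversely, let $f\in\mathcal A_X$, with associated function $\phi$. By §4, it determines one polynomial $a_x$ for each $x\in X^T$. If $x\in F_Y$ and $\lambda\in C_x$, then $Z(x,\lambda)^+\cap\Omega=P(\lambda)y_Y$. Hence (6) holds. This gives (ii). It also gives (i) on $C_x$, and therefore on all of $N$. ∎

Lemmas 3 and 4 complete the proof of Theorem B.

*Proof of Theorem A.* By (6), the isomorphisms $H_G^{2*}(X)\cong\mathcal A_X$ turn pullbacks into inclusions. It remains to show that every $f\in\mathcal A$ lies in some $\mathcal A_{X'}$.

Start with any $X$. Let $x\in F_Y^T$, and let $\mu\in M_Y$ define one of the finitely many hyperplanes of an arrangement for $f_Y$. Write $\mu=\sum c_im_i$ in terms of the normal weights at $x$. Write
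$$\sum c_iD_i=D^+-D^-$$
with $D^\pm$ effective boundary divisors. The fibre of $\mathcal O(D^+-D^-)$ at $x$ has weight $\mu$.

Choose a regular compactification $\pi:X'\to X$ that dominates the blow-ups of all the resulting $G$-stable ideals $\mathcal O(-D^+)+\mathcal O(-D^-)$. An ideal generated by two monomials in local coordinates is principal only if one monomial divides the other. So near each point of $X'$, one of the divisors $\pm\pi^*(D^+-D^-)$ is effective.

At a fixed point $x'$ above $x$, the character $\mu$ is therefore a combination of normal weights with coefficients of one sign. Thus $C_{x'}$ lies on one side of $\ker\mu$.

Every fixed point of the closure of $Ty_Y$ in $X'$ lies above a point of $F_Y^T$. Hence $f\in\mathcal A_{X'}$. This proves the first isomorphism. The second follows by dividing by $S^W_+$ and applying the De Concini–Procesi theorem. ∎

## 6. Proof of Theorem C

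The sums (1)–(3) do not depend on the fans. Indeed, any two fans have a common unimodular refinement. Moreover, both $\prod_{m\in I_C} m^{-1}$ and $\prod_{m\in I_C}(1-e^{-m})^{-1}$ are additive under unimodular subdivision of $C$. These are the localized forms of $\pi_*1=1$ and $R\pi_*\mathcal O=\mathcal O$ for the corresponding proper birational toric morphism $\pi$ to affine space.

Choose $X$ such that $f\in\mathcal A_X$ and each map $\Omega\to\mathbb P(E_j^*)$ extends to $X$. Let $L_j$ be the pullback of $\mathcal O(1)$ to $X$. Take $x\in F_Y^T$ and $\lambda$ in the interior of $C=C_x$, so that $\lambda(t)y_Y\to x$.

The kernel of $\mathfrak g\otimes\mathcal O_X\to\mathcal T$ is a subbundle whose fibre at $y\in\Omega$ is $\mathfrak g_y$. Its fibre at $x$ is therefore $\lim\operatorname{Ad}\lambda(t)\mathfrak g_{y_Y}$. The weights of $\mathcal T_x$ are $\Psi_x$ and $\operatorname{rk}Y$ zeros. Hence $\Psi(Y,\lambda)=\Psi_x$.

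The image of $y_Y$ in $\mathbb P(E_j^*)$ is the evaluation functional. Its limit is the component that is dual to the weight of $E_j|_{Ty_Y}$ on which $\lambda$ is largest. So $(L_j)_x$ has weight $v_{j,C}$.

Thus the fans of the $F_Y$ may be used in (1)–(3), and the tangent weights at $x$ are $I_C$ together with $\Psi_C$. By Theorem B, the pairs $(Y,C)$ index $X^T$ bijectively. Formula (1) is now the localization formula on $X$. Also, $c_1^G(L_j)$ is the family of support functions of the $\Delta_Y(E_j)$.

By Bertini's theorem, general sections of the $E_j$ cut out a smooth subvariety $\bar V\subset X$, possibly empty, that is transversal to all strata. In particular, a general hypersurface in $E_j$ has class $c_1(L_j)$. The logarithmic tangent bundle $\mathcal T_{\bar V}$ fits into an exact sequence
$$0\to\mathcal T_{\bar V}\to\mathcal T|_{\bar V}\to\bigoplus_jL_j|_{\bar V}\to0 .$$
As in [Ki], the logarithmic Gauss–Bonnet formula gives
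$$\chi(V)=\int_{\bar V}c(\mathcal T_{\bar V})=\int_Xc(\mathcal T)\prod_j\frac{c_1(L_j)}{1+c_1(L_j)} .$$
The equivariant version of the last integral is a power series with constant term $\chi(V)$. By localization it equals (2).

By Deligne [De], $\operatorname{Gr}^p_FH^i(V)=H^{i-p}(\bar V,\Lambda^p\mathcal T_{\bar V}^*)$. The exact sequence and the Koszul resolution of $\mathcal O_{\bar V}$ therefore express the genus as
$$\chi\Big(X,\ \Big(\sum_pu^p\Lambda^p\mathcal T^*\Big)\prod_j\frac{1-L_j^{-1}}{1+uL_j^{-1}}\Big).$$
By the Atiyah–Bott fixed point formula, the corresponding $T$-character is (3). ∎

## 7. Computing the ingredients from the orbit datum

Let $E\subset H^0(\Omega,L)$ be a linear system. For general $\lambda$, let $v(Y,\lambda)$ be the vertex of $\Delta_Y(E)$ on which $\lambda$ is largest. Its restriction $\kappa_Y$ to $M_Y^\perp\subset N$ is given by the action of $B_y$ on the fibre $L_y$, for $y\in Y$. If $E$ consists of functions, then $\kappa_Y=0$.

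Both $v$ and $\Psi$ are $W$-equivariant. Both are unchanged when $\lambda$ is translated by $M_Y^\perp$.

Call a root *real* for $Y$ if it vanishes on $M_Y^\perp$. If $\beta$ is not real, we can translate $\lambda$ by $M_Y^\perp$ to a general point of $\ker\beta$. We can then apply an element of $W$ to $(Y,\lambda,\beta)$ so that $\lambda$ is dominant and $\beta=-\alpha$ with $\alpha$ simple. Call this *normal position*.

Let $Y_0$ be the open $B$-orbit. Its stabilizer in $G$ is the parabolic subgroup generated by $B$ and the $P_\alpha$ with $P_\alpha Y_0=Y_0$. Let $\Phi^u$ be the set of roots of its unipotent radical.

The stabilizer of $Y_0$ in $W$ acts on $N/M_{Y_0}^\perp$ as a reflection group, the little Weyl group. Let $\mathcal V\subset N$ be the preimage of its chamber containing the image of $N^+$. Up to the sign convention, this chamber is the valuation cone [Kn94], [Kn95, §6].

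**Proposition 5.** *The following rules determine $\Psi$ from the orbit datum. They determine all $\Delta_Y(E)$ from the orbit datum, the highest weights of $E$, and the characters $\kappa_Y$.*

1. *In normal position, $-\alpha\in\Psi(Y,\lambda)$ if and only if $Y$ is not open in $P_\alpha Y$.*
2. *For general $\lambda\in\mathcal V$, we have $\Psi(Y_0,\lambda)=\Phi^u$, and $v(Y_0,\lambda)$ is the highest weight of $E$ on which $\lambda$ is largest.*
3. *If $(Y,\lambda)$ is not $W$-conjugate to a pair covered by rule 2, then $\Psi(Y,\lambda)$ contains two opposite non-real roots $\pm\alpha$. Pass to normal position. Let $Y'$ be the open orbit in $P_\alpha Y$, and let $\lambda'$ be a general dominant point near $\lambda$. Then $\operatorname{rk}Y'=\operatorname{rk}Y+1$. After restriction to $\ker\alpha$,*
$$v(Y,\lambda)=v(Y',\lambda'),\qquad \Psi(Y,\lambda)\setminus\{\pm\alpha\}=\Psi(Y',\lambda')\setminus\{\alpha\},$$
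*the second being an equality of multisets.*

*Proof.* Choose $X$ as in §6. Let $x\in F_Y^T$ be the point with $\lambda$ in the interior of $C_x$.

*Rule 1.* For generic dominant $\lambda'$ near $\lambda$, the orbit $Y$ is open in the $\lambda'$-cell of $x$. The set $P_\alpha Y$ is open in $Z(x,\lambda)^+$. By (∗), their dimensions differ exactly when $-\alpha\in\Psi_x$.

*Rule 2.* We use the structure of toroidal embeddings [Ti, §29]. Each closed $G$-orbit contains a unique point $z$ fixed by the opposite Borel subgroup $B^-$. For these points $\Psi_z=\Phi^u$, and the cones $C_z$ cover $\mathcal V$. Moreover, $\Omega\setminus Y_0$ is a union of $B$-stable divisors whose closures contain no $G$-orbit.

Since $Bz$ is dense in $Gz$, the point $z$ is not in the closure of any $Y\ne Y_0$. Hence $z\in F_{Y_0}$.

The fibre of the extended line bundle at $z$ is a one-dimensional $B^-$-quotient of $E$, so its weight is a highest weight of $E$. Highest weight vectors do not vanish on $Y_0$, so every highest weight belongs to $\Delta_{Y_0}(E)$. This proves the rule.

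*Rule 3.* Here $Gx$ is not closed. The roots of $\mathfrak g_x$ form a closed set. If this set contained at least one root from each opposite pair, $G_x$ would be parabolic. So $\pm\alpha\in\Psi_x$ for some root $\alpha$.

Let $Z$ be the component through $x$ of the fixed locus of the connected kernel of $\alpha$. By the proof of Lemma 3, $Z$ is a surface. So its tangent weights at $x$ are exactly $\pm\alpha$, and every boundary component through $x$ contains $Z$.

Let $x'\in Z^T$ be the point where both tangent weights of $Z$ are positive multiples of $\alpha$. One of them is $\alpha\in\Psi_{x'}$ and the other is a normal weight. The remaining normal weights at $x'$ are congruent modulo $\alpha$ to those at $x$. Linear independence of the normal weights at $x'$ now shows that $\alpha$ is not real for $Y$.

In normal position we have $\lambda'\in C_{x'}$. By (∗), the $\lambda'$-cell of $x'$ is open in $Z^+$. So $x'\in F_{Y'}$, and $\operatorname{rk}Y'=\operatorname{rk}Y+1$. The two equalities hold because the weights of an equivariant bundle at $x$ and $x'$ agree on $\ker\alpha$.

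*Sufficiency.* Rule 1 decides all non-real roots. In rule 3 we have $\ker\alpha+M_Y^\perp=N$, so a character is determined by its restrictions to these two subspaces. On $M_Y^\perp$, real roots vanish and $v$ equals $\kappa_Y$. Descending induction on the rank, starting from rule 2, determines everything. ∎

## 8. Examples and further consequences

### 8.1. Minimal rank

Suppose all $B$-orbits have the same rank. This includes tori, reductive groups and horospherical spaces. Then $W$ is transitive on $\mathcal B$, and (A2) follows from (A1). If $W_0$ is the stabilizer of $Y_0$, we obtain
$$C^*(\Omega)=\mathrm{PP}_{Y_0}^{W_0}\big/(S^W_+).$$
This recovers the piecewise polynomial descriptions in [Br96] and [Ho], and describes the rings studied in [St] and [HKM]. Outside minimal rank, the orbits of smaller rank and the gluing condition (A2) are needed.

### 8.2. Symmetric spaces

Here $\mathfrak g_y$ is the fixed algebra of an involution $\theta_y$ of $G$. Each $B$-orbit contains a point $y$ with $\theta_yT=T$ [RS]. Such a point is flat, as one sees by taking $\xi$ general with $\theta_y\xi=-\xi$. Taking limits of the vectors $e_\beta+\theta_ye_\beta$, where $e_\beta$ spans $\mathfrak g_\beta$, gives
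$$\Psi(Y,\lambda)=\{\beta:\beta(\lambda)>\beta(\theta_y\lambda)\}\ \cup\ \{\beta:\theta_ye_\beta=-e_\beta\}.$$

Consider the space $GL_d/O_d$ of nondegenerate quadratic forms. Its $B$-orbits are represented by the permutation matrices of the involutions $\tau\in S_d$, and $W$ acts by conjugation. For a simple reflection $s$, the corresponding part of $\mathcal B$ is $\{\tau,s\tau\}$ if $s\tau=\tau s$, and $\{\tau,s\tau s\}$ otherwise [RS].

If $\tau$ has $k$ two-cycles, write the coordinates of $\lambda$ as $z_1,\dots,z_{d-2k}$ at the fixed indices and $a_j\pm b_j$ at the pairs. Then $\mathcal A$ consists of the sequences $(f_k)_{0\le k\le d/2}$ such that:

- $f_k$ is piecewise polynomial, with walls involving only the $z_i$ and the $a_j$;
- $f_k$ is symmetric in the $z_i$, symmetric in the pairs $(a_j,b_j)$, and even in each $b_j$;
- $f_k(z;a_1,b_1,\dots,a_k,0)=f_{k-1}(z,a_k,a_k;a_1,b_1,\dots,a_{k-1},b_{k-1})$.

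The ring of conditions is the quotient by the power sums
$$\sum_i z_i^r+\sum_j\big((a_j+b_j)^r+(a_j-b_j)^r\big),\qquad 1\le r\le d.$$
Restricting to $\sum z_i+2\sum a_j=0$ gives the ring of Schubert's calculus of smooth quadrics in $\mathbb P^{d-1}$.

### 8.3. A space that is neither symmetric nor of minimal rank

Let $\Omega=SL_2^3/\operatorname{diag}SL_2$. Let $a,b,c$ be the fundamental weights. The five $B$-orbits correspond to the coincidence patterns of three points on $\mathbb P^1$. The open orbit has rank three. The other four have rank two and form one $W$-orbit.

So $\mathcal A$ consists of the pairs $(f,g)$ of piecewise polynomial functions on $\mathbb Q^3$ such that:

- $f$ is even in each variable;
- the walls of $g$ contain $(1,1,1)$, and $g(-\lambda)=g(\lambda)$;
- $f=g$ wherever the median of $a,b,c$ is zero.

Identify $\Omega$ with $\{(A_1,A_2,A_3)\in SL_2^3:A_1A_2A_3=1\}$. Let $E$ be spanned by $1$ and the entries of the $A_i$. Up to signed permutations of $a,b,c$, there are two types of cones, with 24 of each.

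| Orbit | $I_C$ | $\Psi_C$ | $v_C$ |
|---|---|---|---|
| open | $a-c,\ b-c,\ 2c$ | $2a,\ 2b,\ 2c$ | $a+b$ |
| closed | $a-b,\ b-c$ | $2a,\ 2b,\ -2b,\ -2c$ | $a-c$ |

In (2), the sum of the four terms with $v_C=a+b$ has degree zero part
$$\frac{(ab-c^2)(a^2-b^2)^2}{2ab\,(a^2-c^2)(b^2-c^2)} .$$
Summing over the twelve values of $v_C$ gives $\chi(V)=-6$ for a general hypersurface $V$.

This can be checked directly. For fixed $A_2$, the equation reads $\operatorname{tr}(QA_1)=h$. Here $Q\neq0$, and $h$ and $\delta=\det Q$ are general affine functions of $A_2\in SL_2$. The fibre has Euler characteristic $2-\mathbf 1_{\delta=0}-\mathbf 1_{h^2=4\delta}$. Integrating over $A_2$ gives $0-2-4=-6$.

### 8.4. Non-toroidal compactifications

Let $X'$ be any smooth complete embedding of $\Omega$, and choose a regular $\pi:X\to X'$. Then $H_G^*(X')$ consists of the compatible tuples that are constant on the fibres of $X^T\to X'^T$. Pullbacks clearly have this property. Conversely, for such a tuple $a$, localization gives $(\pi_*a)_{\pi(x)}=a_x(\pi_*1)_{\pi(x)}=a_x$. Hence $a=\pi^*\pi_*a$.

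### 8.5. Spherical bundles

Let $\mathcal P\to\mathcal M$ be a principal $G$-bundle over a closed oriented manifold, and let $X$ be regular. By Theorem B and the Leray–Hirsch theorem,
$$H^*(\mathcal P\times_GX)=H^*(\mathcal M)\otimes_{S^W}\mathcal A_X .$$
For $f\in\mathcal A_X$ of any degree, the right side of (1) lies in $S^W$. The corresponding characteristic class of $\mathcal P$ is the integral of $f$ along the fibres. This extends the computation of cohomology rings and intersection numbers in [HKM] from toric bundles to bundles with any regular spherical fibre.
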